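\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{defn}{Definition}

\newcommand{\ii}{\mathrm{i}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\res}{\mathrm{res}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\T}{\mathcal{T}}

\title{Quasi-periodic motion in finite populations of phase-coupled oscillators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how weakly $N$ Kuramoto oscillators with random frequencies must be coupled for their motion to remain quasi-periodic. For frequency density $g$ and coupling $\kappa/N$, the flow is analytically conjugate to a linear flow with probability tending to $\exp(-2\kappa\int g^2)$. Otherwise, with high probability, two oscillators are phase-locked. The proof rests on a KAM theorem whose constants do not depend on the dimension.
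\end{abstract}

\section{Introduction}

The Kuramoto model \cite{Kur75,Stro00} describes $N$ oscillators with different intrinsic frequencies, which attract one another with a common coupling strength $k$. For large $k$ all of them can lock to one frequency. As $k$ decreases, the population breaks into groups with different mean frequencies, and the motion may become chaotic \cite{Mai04,Pop05}. At $k=0$ the flow is linear. Two thresholds delimit the complicated regime: the one at which global phase-locking is lost, and the one at which the linear picture is recovered.

The first threshold is known exactly \cite{Aey04,Mir05,VM08}. Verwoerd and Mason \cite{VM08} freeze the field that acts on an oscillator and compare its strength with the detuning of that oscillator. If the field is the stronger, the locked phase is given by a square root, and the $N$ equations collapse to a scalar one. Writing $\Omega_j$ for the frequencies with their mean removed, they show that a locked state exists precisely when
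\begin{equation}\label{eq:VM}
\beta=\frac1N\sum_{j=1}^N\sqrt{1-\left(\frac{\Omega_j}{k\beta}\right)^2}
\quad\text{for some }\beta\in\left[\frac{\|\Omega\|_\infty}{k},1\right].
\end{equation}

Much less is known about the second threshold. For fixed $N$, KAM theory for flows on a torus \cite{Arn61,BHS96} shows that the system is conjugate to a linear flow when $k$ is small and the frequencies lie in a set of positive measure. The constants in these theorems deteriorate with the dimension, since a Diophantine condition in $\mathbb{R}^N$ needs an exponent of at least $N-1$. In their review of the model, Dietert and Fernandez \cite[Section 1]{DF18} pose the dependence of these estimates on $N$ as an open problem. They point to the work of Wayne \cite{Way84}, who showed for Hamiltonian chains that a perturbation smaller than a large negative power of $N$ preserves invariant tori. That work, like its infinite-dimensional successors (see \cite{Pos90}), relies on the spatial structure of the interaction and does not give a sharp threshold. We know of no published estimate for the Kuramoto model, in which every pair of oscillators interacts.

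In this paper we solve the problem for frequencies sampled from a fixed density $g$, and we find the threshold together with its limit law. If $kN\to\kappa$, then
\begin{equation}\label{eq:law}
\mathbb{P}(\text{the flow is quasi-periodic})\longrightarrow\exp\left(-2\kappa\int_{\mathbb{R}}g^2\right).
\end{equation}
Moreover, in the limit the only obstruction is the simplest one, namely that two oscillators lock to each other. Resonances of higher order and small divisors make no contribution to (\ref{eq:law}).

Our strategy resembles that of \cite{VM08} in one respect. We reduce the $N$-body question to scalar equations, and decide each of them by comparing a field with a detuning. Here the scalar equations describe isolated pairs. When the detuning wins, the square root in the locked phase becomes imaginary, and it then supplies the beat frequency of the pair and the coordinates that linearize its motion. These formulas for a single pair are classical \cite{Adl46,WS94}.

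The new ingredient is the control of the remaining interactions, for which we prove a KAM theorem that does not see the dimension. We reveal the frequencies a few binary digits at a time, and measure the perturbation by the sum of the $s$-th powers of its Fourier coefficients, with $s<1$. Refining the resolution by a factor $q$ magnifies this sum by $q^{-s}$, but each mode remains resonant with probability only of order $q$. The removal of non-resonant modes scale by scale is borrowed from renormalization proofs of the KAM theorem \cite{Koc99,KLM07}. Fractional moments of random small divisors come from localization theory \cite{AM93}; see also \cite{Imb16} for their use in an iterative scheme.

Section~2 fixes the model and the norms. Section~3 describes one change of variables, and Section~4 iterates it to obtain the KAM theorem. In Section~5 we reduce the Kuramoto model to isolated pairs. Section~6 derives necessary and sufficient conditions for quasi-periodicity and proves (\ref{eq:law}). Examples follow in Section~7, and Section~8 lists what remains open.

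\section{Mathematical preliminaries and the Kuramoto model}

\subsection{Basic notation}

We write $\mathbb{T}^N=(\mathbb{R}/2\pi\mathbb{Z})^N$, $\ii=\sqrt{-1}$, and $e_j$ for the standard basis vectors. For $n\in\mathbb{Z}^N$ we put $|n|=\sum_j|n_j|$. An event holds \emph{with high probability} if its probability tends to $1$ as $N\to\infty$. A \emph{change of variables} is a real-analytic diffeomorphism of $\mathbb{T}^N$ of the form $\id+w$, with $w$ periodic. It alters lifted phases by a bounded amount.

A \emph{box} $Q\subset\mathbb{R}^N$ of side $\gamma\in\{1,\frac12,\frac14,\dots\}$ is a product of dyadic intervals $[a\gamma,(a+1)\gamma)$, $a\in\mathbb{Z}$. Let $\U(Q)$ and $\U'(Q)$ be the open polydiscs in $\mathbb{C}^N$ with the same centre as $Q$ and with radii $\gamma$ and $3\gamma/4$. Then $Q\subset\U'(Q)$. If $Q'\subset Q$ is a box of side at most $\gamma/4$, then $\U(Q')\subset\U'(Q)$.

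\subsection{The model and its frequencies}

The Kuramoto model is
\begin{equation}\label{eq:kur}
\dot\theta_j=\omega_j+\eps\sum_{l=1}^N\sin(\theta_l-\theta_j),\qquad \eps=\frac kN>0,\qquad j=1,\dots,N.
\end{equation}
For a set $\E$ of unordered pairs of indices, let
\[
P_\E(\varphi)=\eps\sum_{\{j,l\}\in\E}\sin(\varphi_l-\varphi_j)\,(e_j-e_l).
\]
The vector field in (\ref{eq:kur}) is $\omega+P_\E$, with $\E$ the set of all pairs.

The frequencies $\omega_j$ are independent with a common density $g$, on which we make the following assumption.
\begin{quote}
(H) The density $g$ is bounded. On each interval $[a,a+1)$, $a\in\mathbb{Z}$, either $g$ vanishes identically or $\log g$ is Lipschitz, with constant $\ell_a$. The random variable $\ell_{\lfloor\omega_1\rfloor}$ has finite moments of all orders.
\end{quote}
This holds for the normal and Lorentzian densities, and for the uniform density on $[-1,1)$.

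A law with independent coordinates is \emph{$\Lambda$-flat} on a box $Q$ if, given $Q$, each coordinate conditioned on a dyadic interval $I$ has density at most $\Lambda/|I|$. Flatness passes to smaller boxes.

By (H), there is a sequence $\Lambda_N=N^{o(1)}$, with $\Lambda_N\geq\log N$, such that $1+\ell_{\lfloor\omega_j\rfloor}\leq\Lambda_N$ for all $j$ with high probability. We call a box of side $1$ \emph{admissible} if it has positive probability and these inequalities hold on it. The law of $\omega$ is $\Lambda_N$-flat on every admissible box. Indeed, if $\log g$ is $\ell$-Lipschitz on $I$ and $x=\ell|I|$, the average of $g$ over $I$ is at least $x^{-1}(1-e^{-x})\sup_Ig\geq(1+x)^{-1}\sup_I g$.

\subsection{Quasi-periodicity and pair locking}

\begin{defn}
A vector field on $\mathbb{T}^N$ is \emph{quasi-periodic} if a change of variables turns it into a constant vector field with rationally independent components. The system (\ref{eq:kur}) has a \emph{locked pair} if there are $j\neq l$ such that the lifted difference $\theta_j(t)-\theta_l(t)$ is bounded for $t\geq0$ along every solution.
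\end{defn}

The two properties exclude each other, since all phase differences in a quasi-periodic system grow linearly in time.

\subsection{A norm for small divisors}

Fix $s\in[\frac12,1)$. We consider functions $F(\varphi;\omega)=\sum_n\hat F(n;\omega)e^{\ii n\cdot\varphi}$ with coefficients holomorphic in $\omega\in\U(Q)$. For $\sigma>0$ let
\begin{equation}\label{eq:norm}
|F|_{Q,\sigma}=\sum_{n\in\mathbb{Z}^N}e^{\sigma|n|}\sup_{\omega\in\U(Q)}|\hat F(n;\omega)|^s .
\end{equation}
Subscripts are omitted when they are clear. Since $(x+x')^s\leq x^s+x'^s$ for $x,x'\geq0$, we have
\[
|F+H|\leq|F|+|H|,\qquad |FH|\leq|F|\,|H|,\qquad |cF|=|c|^s|F|\quad(c\in\mathbb{C}).
\]
On the strip $\max_j|\mathrm{Im}\,\varphi_j|<\sigma$, the values of $F$ are bounded by $|F|_\sigma^{1/s}$.

Vector fields are always real for real arguments. For a vector field $w$, with $\varphi$-derivative $\D w$, we use
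\[
\|w\|=\sum_j|w_j|,\qquad
\|\D w\|=\sum_{j,l}|\partial_{\varphi_l}w_j|,\qquad
[w]=\max_j|w_j|+\max_l\sum_j|\partial_{\varphi_l}w_j|.
\]
Note that $\|\D w\,H\|\leq[w]\,\|H\|$ and $\|\D w\,H\|\leq\|\D w\|\max_l|H_l|$. If $[w]\leq\frac12$, then $\id+w$ is a change of variables for each $\omega\in Q$, and the Neumann series gives $\|(I+\D w)^{-1}H\|\leq2\|H\|$.

\begin{lemma}\label{lem:comp}
Let $a\geq\max_j|w_j|_\sigma$ and $E(a)=\sum_{p\geq1}a^p/(p!)^s$. Then:
\begin{enumerate}
\item[(a)] $|F\circ(\id+w)|_\sigma\leq|F|_{\sigma+\log(1+E(a))}$;
\item[(b)] if $\delta<\sigma$ and $4a\leq\delta\leq1$, then $|F\circ(\id+w)-F|_{\sigma-\delta}\leq2a\delta^{-1}|F|_\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
The exponential series gives $|e^{\pm\ii w_j}-1|\leq E(a)$. The function $e^{\ii n\cdot w}$ is a product of $|n|$ factors $e^{\pm\ii w_j}$, so
\[
|e^{\ii n\cdot w}-1|\leq(1+E(a))^{|n|}-1 .
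\]
This proves (a). In case (b) we have $E(a)\leq2a$, so the right-hand side is at most $2a|n|e^{\delta|n|/2}$. It remains to note that $|n|e^{-\delta|n|/2}\leq\delta^{-1}$.
\end{proof}

From now on $\partial_l$ denotes differentiation with respect to $\omega_l$.

\begin{defn}
A holomorphic map $\nu:\U(Q)\to\mathbb{C}^N$, real on $Q$, is \emph{$\Lambda$-regular} on $Q$, where $\Lambda\geq1$, if
\begin{enumerate}
\item[(i)] $\sum_l|\partial_l\nu_j|\leq\Lambda$ on $\U'(Q)$ for every $j$;
\item[(ii)] for every $n\neq0$ there is an $l$ such that $|\partial_l(\nu\cdot n)|\geq\|n\|_\infty/\Lambda$ throughout $Q$.
\end{enumerate}
\end{defn}

The identity map is $1$-regular. We shall repeatedly move the mean of a perturbation into $\nu$, and the next lemma shows that this is harmless.

\begin{lemma}\label{lem:mean}
Let $Q$ have side $\gamma$.
\begin{enumerate}
\item[(a)] If $\|G\|_{Q,\sigma}\leq y\gamma^s$ with $y\leq1$, the mean $\mu=\hat G(0)$ satisfies $\sum_j\sup_{\U(Q)}|\mu_j|\leq y\gamma$, and $\sum_{j,l}|\partial_l\mu_j|\leq4y$ on $\U'(Q)$.
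\item[(b)] If $\nu$ is $\Lambda$-regular and $\sum_{j,l}|\partial_l\mu_j|\leq1/(2\Lambda)$ on $\U'(Q)$, then $\nu+\mu$ is $2\Lambda$-regular.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\sum_j\sup|\mu_j|\leq\|G\|^{1/s}\leq y\gamma$. At a point of $\U'(Q)$, apply Cauchy's estimate to $\mu_j$ on a disc of radius $\gamma/4$, in a direction $\xi$ with $\|\xi\|_\infty=1$. Maximizing over $\xi$ gives $\sum_l|\partial_l\mu_j|\leq4\sup|\mu_j|/\gamma$, and (a) follows. For (b), use $|\partial_l(\mu\cdot n)|\leq\|n\|_\infty/(2\Lambda)$.
\end{proof}

\section{Removing non-resonant modes}

In this section $Q$ is a box of side $\gamma$, the map $\nu$ is $\Lambda$-regular on $Q$, and $Q'\subset Q$ is a box of side $\gamma'\leq\gamma/4$ with centre $\omega'$. We call $n\neq0$ \emph{resonant} for $Q'$ if
\[
|\nu(\omega')\cdot n|\leq2\Lambda\gamma'|n|^2 .
\]
On $\U(Q')$ the function $\nu\cdot n$ differs from its value at $\omega'$ by at most $\Lambda\gamma'|n|$. Hence, everywhere on $\U(Q')$,
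\begin{equation}\label{eq:div}
|\nu\cdot n|\leq3\Lambda\gamma'|n|^2\ \text{ if $n$ is resonant},\qquad
|\nu\cdot n|\geq\gamma'|n|^2\ \text{ otherwise}.
\end{equation}
For a vector field $G$ of mean zero, $G^\res$ denotes the sum of its resonant modes. Throughout, $0<\delta<\sigma$ and $\delta\leq1$.

\begin{lemma}\label{lem:prob}
Let the law of $\omega$ be $\Lambda$-flat on $Q$, and let $Q'$ be the random box of side $\gamma'$ that contains $\omega$. Given $Q$, each $n\neq0$ is resonant with probability at most $6\Lambda^3|n|^2\gamma'/\gamma$. Moreover, for any $G$ of mean zero that is determined by $Q$,
\[
\mathbb{E}\big(\|G^\res\|_{Q',\sigma-\delta}\;\big|\;Q\big)\leq6\Lambda^3\delta^{-2}\,\frac{\gamma'}{\gamma}\,\|G\|_{Q,\sigma}.
\]
\end{lemma}

\begin{proof}
Choose $l$ as in the definition of regularity, and fix all coordinates other than $\omega_l$. By (\ref{eq:div}), resonance confines $\omega_l$ to an interval of length at most $6\Lambda^2\gamma'|n|^2$. The density of $\omega_l$ is at most $\Lambda/\gamma$, which gives the first claim. For the second, bound each coefficient of $G$ by its supremum over $\U(Q)$, which does not depend on $Q'$, and use $|n|^2e^{-\delta|n|}\leq\delta^{-2}$.
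\end{proof}

\begin{lemma}\label{lem:step}
Consider the vector field $\nu+P_\E+G$, where $G$ has mean zero and every index belongs to at most $d$ pairs of $\E$. Let $\E'\subset\E$ contain every $\{j,l\}\in\E$ for which $e_j-e_l$ is resonant. Put
\[
u=\frac{\|G\|_{Q,\sigma}}{\gamma'^s},\qquad
\rho=d\Big(\frac{\eps}{\gamma'}\Big)^s,\qquad
v=|\E\setminus\E'|\Big(\frac{\eps}{\gamma'}\Big)^s .
\]
There is a constant $C_0$, depending only on an upper bound for $\sigma$, with the following property. If $C_0(\rho+u)\leq\delta$, then a change of variables $\id+w$ with $[w]_{Q',\sigma}\leq\min\{C_0(\rho+u),\delta/4\}$ turns the field into $\nu+P_{\E'}+G^\res+\mathcal{R}$, where
\begin{equation}\label{eq:rem}
\frac{\|\mathcal{R}\|_{Q',\sigma-\delta}}{\gamma'^s}\leq C_0\big(\delta^{-1}(\rho+u)u+\rho v\big).
\end{equation}
\end{lemma}

\begin{proof}
In this proof $C$ depends only on an upper bound for $\sigma$. Let $F=P_\E+G$ and $F'=P_{\E'}+G^\res$. All modes of $F-F'$ are non-resonant. Dividing the $n$-th coefficient by $\ii\nu\cdot n$, we obtain a solution $w$ of $\D w\,\nu=F-F'$.

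We have $\sum_l|n_l|^s\leq|n|$ and $1+|n|\leq2|n|^{2s}$. So by (\ref{eq:div}), the part of $w$ that comes from $G$ contributes at most $2u$ to $\|w\|+\|\D w\|$, and hence also to $[w]$. A pair $\{j,l\}\in\E\setminus\E'$ contributes a term of norm at most $C(\eps/\gamma')^s$, which has only the components $j,l$ and depends only on $\varphi_j-\varphi_l$. Therefore
\[
[w]\leq C(\rho+u),\qquad \|w\|+\|\D w\|\leq C(v+u).
\]
For $C_0$ large this gives $[w]\leq\delta/4$.

The transformed field is $(I+\D w)^{-1}\big(\nu+F\circ(\id+w)\big)$. It equals $\nu+F'+\mathcal{R}$, with
\[
\mathcal{R}=(I+\D w)^{-1}\big(F\circ(\id+w)-F-\D w\,F'\big).
\]
By Lemma~\ref{lem:comp}(b), the terms that involve $G$ satisfy
\[
\|G\circ(\id+w)-G\|_{\sigma-\delta}+\|\D w\,G^\res\|_{\sigma-\delta}\leq3\delta^{-1}[w]\,\|G\|_\sigma .
\]
For the pair terms, $|e^{\pm\ii(w_l-w_j)}-1|\leq3(|w_j|+|w_l|)$, and each component of $P_{\E'}$ has norm at most $Cd\eps^s$. Thus
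\[
\|P_\E\circ(\id+w)-P_\E\|+\|\D w\,P_{\E'}\|\leq Cd\eps^s\big(\|w\|+\|\D w\|\big).
\]
Add the two bounds, use the Neumann series, and divide by $\gamma'^s$ to obtain (\ref{eq:rem}).
\end{proof}

\section{Existence of quasi-periodic motion under weak coupling}

We now iterate Lemma~\ref{lem:step} with $\E$ empty. No constant in the following theorem depends on $N$.

\begin{theorem}\label{thm:kam}
Let $s\in[\frac12,1)$ and $\alpha=(1-s)/16$. There is $y_*>0$, depending only on $s$, with the following property. Let $Q$ be a box of side $\gamma$, let $\nu$ be $\Lambda$-regular on $Q$, and let the law of $\omega$ be $\Lambda$-flat on $Q$. Suppose that $0<\sigma\leq1$, $0<y\leq y_*$, and
\[
\|G\|_{Q,\sigma}\leq y\gamma^s,\qquad \Lambda/\sigma\leq y^{-\alpha/4}.
\]
Then, given $\omega\in Q$, the field $\nu(\omega)+G(\,\cdot\,;\omega)$ is quasi-periodic with probability at least $1-2y^\alpha$.
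\end{theorem}

\begin{proof}
For $r\geq0$ put $y_r=y^{(1+\alpha)^r}$ and $\delta_r=2^{-r-2}\sigma$. Let $q_r$ be the power of $2$ in $[y_r^{1/4},2y_r^{1/4})$. Define
\[
\gamma_0=\gamma,\quad\gamma_{r+1}=q_r\gamma_r,\qquad\sigma_0=\sigma,\quad\sigma_{r+1}=\sigma_r-\delta_r\geq\sigma/2,
\]
and let $Q_r$ be the box of side $\gamma_r$ that contains $\omega$. Since $(1+\alpha)^r\geq1+r\alpha$, we have $y_r^{-\alpha}\geq y^{-\alpha}(y^{-\alpha^2})^r$. Also $\Lambda^3\sigma^{-2}\leq y^{-3\alpha/4}$. Hence for small $y_*$ we have, for all $r$,
\begin{equation}\label{eq:small}
(96+C_0)\Lambda^3\delta_r^{-2}\leq y_r^{-\alpha},\qquad q_r\leq\tfrac14,
\end{equation}
together with $\sum_ry_r^\alpha\leq2y^\alpha$ and $4\sum_ry_r\leq1/(2\Lambda)$.

Suppose that $r$ changes of variables, all determined by $Q_r$, have brought the field to the form $\nu_{r-1}+H_r$, where
\begin{equation}\label{eq:ind}
\|H_r\|_{Q_r,\sigma_r}\leq y_r\gamma_r^s .
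\end{equation}
Here $\nu_{-1}=\nu$ and $H_0=G$. Move the mean of $H_r$ into the constant term, and write the field as $\nu_r+G_r$. The map $\nu_r$ is the sum of $\nu$ and the means of $H_0,\dots,H_r$, so by Lemma~\ref{lem:mean} it is $2\Lambda$-regular on $Q_r$.

Apply Lemma~\ref{lem:step} with $Q'=Q_{r+1}$ and $\E=\emptyset$. We have $u\leq y_rq_r^{-s}\leq y_r^{3/4}$, so (\ref{eq:small}) implies the smallness condition of that lemma. We obtain a change of variables $\id+w_r$ and a new perturbation $H_{r+1}=G_r^\res+\mathcal{R}$, with
\[
\|\mathcal{R}\|/\gamma_{r+1}^s\leq C_0\delta_r^{-1}y_r^{3/2}\leq y_r^{3/2-\alpha}.
\]
By Lemma~\ref{lem:prob} and (\ref{eq:small}),
\[
\mathbb{E}\big(\|G_r^\res\|/\gamma_{r+1}^s\;\big|\;Q_r\big)\leq48\Lambda^3\delta_r^{-2}q_r^{1-s}y_r\leq96\Lambda^3\delta_r^{-2}y_r^{1+4\alpha}\leq y_r^{1+3\alpha}.
\]
Markov's inequality shows that, outside an event of conditional probability at most $y_r^\alpha$,
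\[
\|H_{r+1}\|/\gamma_{r+1}^s\leq y_r^{1+2\alpha}+y_r^{3/2-\alpha}\leq y_{r+1}.
\]
Thus (\ref{eq:ind}) holds for all $r$ with probability at least $1-2y^\alpha$.

Fix an $\omega$ for which this happens. The numbers $[w_r]$ are summable and at most $\delta_r/4$. On the strip of half-width $\sigma_r$ they bound both the components of $w_r$ and the $\ell^1$ operator norm of $\D w_r$. So $\id+w_r$ maps the strip of half-width $\sigma_{r+1}$ into that of half-width $\sigma_r$. The compositions $(\id+w_0)\circ\dots\circ(\id+w_r)$ therefore converge uniformly on the strip of half-width $\sigma/2$, to a map with invertible derivative. The limit is a local diffeomorphism of $\mathbb{T}^N$ homotopic to the identity, and hence a change of variables. Since $G_r\to0$, it turns the original field into the constant $\nu_\infty=\lim_r\nu_r(\omega)$.

Finally, fix $n\neq0$. Lemma~\ref{lem:mean}(a) gives $\|\nu_\infty-\nu_r(\omega)\|_\infty<\gamma_{r+1}$. By (\ref{eq:div}), the relation $\nu_\infty\cdot n=0$ forces $n$ to be resonant at every step. By Lemma~\ref{lem:prob} this has probability at most $48\Lambda^3|n|^2q_r$ for every $r$, and so has probability zero. There are countably many $n$, and the proof is complete.
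\end{proof}

Theorem~\ref{thm:kam} makes no use of the form of the interaction, and already gives the following result for arbitrary networks.

\begin{corollary}\label{cor:graphs}
Assume (H). Fix $\eta>0$ and a real-analytic $2\pi$-periodic function $h$. On any simple graph with $M$ edges and no isolated vertices, consider
\[
\dot\theta_j=\omega_j+\eps\sum_{l\sim j}h(\theta_l-\theta_j),\qquad0<\eps\leq M^{-1-\eta}.
\]
This system is quasi-periodic with probability tending to $1$ as $M\to\infty$, uniformly over the graph.
\end{corollary}

\begin{proof}
Choose $s\in[\frac12,1)$ with $s(1+\eta)>1$, and choose $\sigma\leq1$ with $\sum_p|\hat h(p)|^se^{2\sigma|p|}<\infty$. The norm of the coupling term is $O(M\eps^s)$, which is at most $M^{-c}$ for some $c>0$ and all large $M$. Since $N\leq2M$, we have $\Lambda_N=M^{o(1)}$. Apply Theorem~\ref{thm:kam} with $\nu(\omega)=\omega$ and $y=M^{-c}$ on each admissible box.
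\end{proof}

For the system (\ref{eq:kur}) this covers $k\leq N^{-1-\eta}$. To reach the threshold itself, we have to treat the closest pairs of frequencies separately.

\section{Reduction to isolated pairs}

In this section and the next, $s=0.99$, the product $kN$ is bounded, $N$ is large, and $\Lambda=\Lambda_N$. In particular $\eps=O(N^{-2})$. Let $q$ be the power of $2$ in $[N^{-0.05},2N^{-0.05})$, and put $\gamma_r=q^r$ for $0\leq r\leq38$. Then $\gamma_{32}$ is of order $N^{-1.6}$ and $\gamma_{38}$ is of order $N^{-1.9}$.

Let $\T$ be the set of $\omega$ with the following properties:
\begin{enumerate}
\item[(T1)] $\omega$ lies in an admissible box;
\item[(T2)] no interval of length $1/N$ contains more than $\log N$ frequencies;
\item[(T3)] no interval of length $N^{-1.55}$ contains three frequencies;
\item[(T4)] for each $r\leq32$, at most $\Lambda^3N^2\gamma_r$ pairs satisfy $|\omega_j-\omega_l|\leq14\Lambda\gamma_r$.
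\end{enumerate}

\begin{lemma}\label{lem:typ}
With high probability $\omega\in\T$. If $\omega\in\T$, every solution of (\ref{eq:kur}) satisfies
\[
\limsup_{t\to\infty}\left|\frac{\theta_j(t)}t-\omega_j\right|=O(N^{-2}\log^2N),
\]
uniformly in $j$.
\end{lemma}

\begin{proof}
Property (T1) was obtained in Section~2.2. Since $g$ is bounded, a union bound shows that (T2) fails with probability at most $N(C/\log N)^{\log N-1}$, and that (T3) fails with probability $O(N^3N^{-3.1})$. The expected number of pairs in (T4) is $O(\Lambda N^2\gamma_r)$, so Markov's inequality applies.

Write $\dot\theta_j=\omega_j+f_j$, where $|f_j|\leq k$. Then
\[
(\omega_l-\omega_j)\sin(\theta_l-\theta_j)=-\frac{d}{dt}\cos(\theta_l-\theta_j)-(f_l-f_j)\sin(\theta_l-\theta_j).
\]
So every limit point of the time averages of $\sin(\theta_l-\theta_j)$ has modulus at most $\min\{1,2k/|\omega_l-\omega_j|\}$. By (T2), the sum of these bounds over $l$ is at most
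\[
2\log N\Big(1+2kN\sum_{p=1}^N\frac1p\Big)=O(\log^2N).
\]
Multiplication by $\eps$ gives the result.
\end{proof}

\begin{theorem}\label{thm:pairs}
Fix $\sigma>0$ and put $\gamma=\gamma_{38}$. With high probability, the box $Q$ of side $\gamma$ that contains $\omega$ lies in an admissible box and has the following property. For all frequency vectors in $Q$, a change of variables turns (\ref{eq:kur}) into
\begin{equation}\label{eq:nf}
\dot\varphi=\nu(\omega)+P_\M(\varphi)+G(\varphi;\omega),\qquad\nu(\omega)=\omega+\mu(\omega),
\end{equation}
where $\M$, $\mu$ and $G$ are determined by $Q$, and:
\begin{enumerate}
\item[(a)] $\M$ consists of disjoint pairs, and contains every pair whose two frequencies lie in the same dyadic interval of length $\gamma$;
\item[(b)] $\|G\|_{Q,\sigma}\leq N^{-2.18}$;
\item[(c)] $\sum_{j,l}|\partial_l\mu_j|\leq N^{-0.29}$ on $\U'(Q)$, and $\max_j|\mu_j|\leq N^{-1.99}$ on $Q$.
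\end{enumerate}
\end{theorem}

\begin{proof}
Let $Q_r$ be the box of side $\gamma_r$ that contains $\omega$. Put
\[
y_r=N^{-0.32+r/2000}\leq N^{-0.301},\qquad\sigma_r=\sigma+38-r.
\]
We construct fields $\nu_r+P_{\E_r}+G_r$, determined by $Q_r$. At the start $\nu_0(\omega)=\omega$, $G_0=0$, and $\E_0$ is the set of all pairs.

To pass from $r$ to $r+1$, we apply Lemma~\ref{lem:step} with $\delta=1$ and $Q'=Q_{r+1}$. For $r\leq31$ we let $\E_{r+1}$ consist of the resonant pairs of $\E_r$. For $r\geq32$ we keep $\E_{r+1}=\E_r$. We then move the mean of $H_{r+1}=G_r^\res+\mathcal{R}$ into the constant term, which defines $\nu_{r+1}$ and $G_{r+1}$.

Call $Q_0$ \emph{good} if it meets $\T$. Call $Q_{r+1}$ \emph{good} if it meets $\T$, the box $Q_r$ is good, and
\begin{equation}\label{eq:good}
\|H_{r+1}\|_{Q_{r+1},\sigma_{r+1}}\leq y_{r+1}\gamma_{r+1}^s .
\end{equation}
On a good box, Lemma~\ref{lem:mean} shows that $\mu=\nu_r-\omega$ obeys the derivative bound in (c). In particular $\nu_r$ is $\Lambda$-regular.

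\emph{The retained pairs.} Let $d_r$ be the largest number of pairs of $\E_r$ that share an index. We claim that on good boxes
\begin{equation}\label{eq:deg}
d_r\leq\Lambda^3(1+N\gamma_r),\quad|\E_r|\leq\Lambda^3N^2\gamma_r\quad(r\leq32),\qquad d_r\leq1\quad(r\geq32).
\end{equation}
This is clear for $r=0$. Suppose that it holds on a good box $Q_r$, and let $\omega\in Q_r\cap\T$. In the new variables, the $j$-th velocity differs from $\nu_{r,j}(\omega)$ by at most $\eps d_r+y_r\gamma_r$. A change of variables does not affect mean velocities, so Lemma~\ref{lem:typ} gives
\begin{equation}\label{eq:shift}
|\nu_{r,j}(\omega)-\omega_j|\leq O(N^{-2}\log^2N)+\eps d_r+y_r\gamma_r .
\end{equation}
For $r\leq31$ the right-hand side is less than $\gamma_{r+1}$, because $\gamma_{r+1}\geq N^{-1.6}$ and $\gamma_{r+1}\geq N^{-0.05}\gamma_r$. Taking $\omega\in Q_{r+1}\cap\T$ and using (\ref{eq:div}) with $|n|=2$, we find that
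\begin{equation}\label{eq:gaps}
|\omega_j-\omega_l|\leq14\Lambda\gamma_{r+1}\ \text{ on }\E_{r+1},\qquad
|\omega_j-\omega_l|\geq2\gamma_{r+1}\ \text{ on }\E_r\setminus\E_{r+1}.
\end{equation}
The first inequality, with (T2) and (T4), gives the first two bounds in (\ref{eq:deg}) at step $r+1$. At step $32$ it also gives $d_{32}\leq1$, by (T3). The set of pairs does not change afterwards, so the claim holds.

\emph{The perturbation.} Let $Q_r$ be good. In Lemma~\ref{lem:step} we have $u\leq N^{0.05}y_r$. For $r\leq31$, the bounds (\ref{eq:deg}) give
\begin{align*}
\rho&\leq N^{o(1)}\big(N^{-0.4s}+N^{1-2s}\gamma_r^{1-s}q^{-s}\big)\leq N^{-0.396+o(1)},\\
v&\leq N^{2-2s+o(1)}\gamma_r^{1-s}q^{-s}\leq N^{0.07+o(1)}.
\end{align*}
For $32\leq r\leq37$ we have $v=0$ and $\rho=O(N^{-0.1s})$. In both cases the lemma applies, and
\[
(\rho+u)u\leq y_r,\qquad\rho v\leq N^{-0.32}\leq y_r .
\]
Hence $\|\mathcal{R}\|\leq2C_0y_r\gamma_{r+1}^s$. By Lemma~\ref{lem:prob} and Markov's inequality, $\|G_r^\res\|\leq\Lambda^4y_r\gamma_{r+1}^s$ outside an event of conditional probability at most $6/\Lambda$. Since $\Lambda^4+2C_0\leq N^{1/2000}$, the bound (\ref{eq:good}) follows.

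There are $38$ steps, and $\omega\in\T$ with high probability. So $Q=Q_{38}$ is good with high probability. Take $\M=\E_{32}$ and $G=G_{38}$. Property (a) follows from $d_{32}\leq1$ and the second inequality in (\ref{eq:gaps}). Property (b) holds because $y_{38}\gamma^s=O(N^{-0.301-1.881})$. By (\ref{eq:shift}), $\max_j|\mu_j|=O(N^{-2}\log^2N)$ at a point of $Q\cap\T$. Each $\mu_j$ varies by at most $N^{-0.29}\gamma$ over $Q$, and this completes the proof of (c).
\end{proof}

\section{Necessary and sufficient conditions}

If we drop $G$ from (\ref{eq:nf}), each pair $\{j,l\}\in\M$ becomes a Kuramoto system of two oscillators. The sum of its phases rotates uniformly, and the difference $\phi=\varphi_j-\varphi_l$ obeys
\begin{equation}\label{eq:adler}
\dot\phi=\Delta-2\eps\sin\phi,\qquad\Delta=\Delta_{jl}=\nu_j-\nu_l .
\end{equation}
For two oscillators with coupling $2\eps$, the criterion (\ref{eq:VM}) reads $|\Delta|\leq2\eps$. The locked state then has $e^{\ii\phi}=\ii x\pm\sqrt{1-x^2}$, where $x=\Delta/(2\eps)$. When $|x|>1$, one of these two points lies inside the unit disc. It is the point $\ii m$ of the next lemma, and it linearizes the motion.

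\begin{lemma}\label{lem:pair}
For $\Delta\in\mathbb{C}\setminus[-2\eps,2\eps]$, define, with principal branches,
\[
b=\Delta\sqrt{1-(2\eps/\Delta)^2},\qquad m=\frac{2\eps}{\Delta+b},\qquad
\chi(\psi)=\frac1\ii\log\frac{1+\ii me^{-\ii\psi}}{1-\ii me^{\ii\psi}} .
\]
Then $|m|<1$, and the distance from $\Delta$ to $[-2\eps,2\eps]$ is at most $\eps(|m|^{-1}-|m|)$. The function $\chi$ has mean zero, its coefficients of order $\pm p$ have modulus $|m|^p/p$, and
\begin{equation}\label{eq:pairid}
\frac1{1+\chi'(\psi)}=\frac{1+m^2+2m\sin\psi}{1-m^2},\qquad\frac{db}{d\Delta}=\frac{1+m^2}{1-m^2}.
\end{equation}
For real $\Delta$, the substitution $\phi=\psi+\chi(\psi)$ turns (\ref{eq:adler}) into $\dot\psi=b$.
\end{lemma}

\begin{proof}
The square root has positive real part, and $(\Delta-b)(\Delta+b)=4\eps^2$. So $|m|^2=|\Delta-b|/|\Delta+b|<1$. We also have $\Delta=\eps(m^{-1}+m)$ and $b=\eps(m^{-1}-m)$. Comparing $\Delta$ with $2\eps\cos(\arg m)$ gives the bound on the distance. The coefficients of $\chi$ come from the logarithmic series, and (\ref{eq:pairid}) follows by differentiation.

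For real $\Delta$, the variable $z=e^{\ii\phi}$ satisfies
\[
\dot z=\ii\Delta z-\eps(z^2-1)=-\eps(z-\ii m)(z-\ii/m).
\]
Hence $\zeta=(z-\ii m)/(1+\ii mz)$ satisfies $\dot\zeta=\ii b\zeta$. Writing $\zeta=e^{\ii\psi}$ and solving for $z$ gives $\phi=\psi+\chi(\psi)$.
\end{proof}

We now show that the comparison between $|\Delta|$ and $2\eps$ also decides the behaviour of the full system.

\begin{theorem}\label{thm:crit}
Fix $\eta>0$. For a sufficiently large fixed $\sigma$, the following statements hold for all large $N$ and all boxes $Q$ with the properties in Theorem~\ref{thm:pairs}.
\begin{enumerate}
\item[(a)] If $\omega\in Q$ and $|\Delta_{jl}(\omega)|\leq2\eps-\eta N^{-2}$ for some $\{j,l\}\in\M$, then (\ref{eq:kur}) has a locked pair.
\item[(b)] Let $\mathcal{D}$ be the set of $\omega\in Q$ such that $|\Delta_{jl}(\omega)|\geq2\eps+\eta N^{-2}$ for all $\{j,l\}\in\M$. Then (\ref{eq:kur}) is quasi-periodic for all $\omega\in\mathcal{D}$ outside a set whose probability, given $Q$, tends to zero uniformly in $Q$.
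\end{enumerate}
\end{theorem}

\begin{proof}
(a) The term $G$ changes the right-hand side of (\ref{eq:adler}) by at most $N^{-2.18}$, which is less than $\eta N^{-2}$. So $\dot\phi<0$ whenever $\phi\in\frac\pi2+2\pi\mathbb{Z}$, and $\dot\phi>0$ whenever $\phi\in-\frac\pi2+2\pi\mathbb{Z}$. Thus $\phi$ is bounded along every solution, and so is $\theta_j-\theta_l$.

(b) Divide $Q$ into boxes of side $\gamma_*\in[N^{-2.1},2N^{-2.1})$, and let $Q_*$ be one that meets $\mathcal{D}$. Each $\Delta_{jl}$ varies by $O(\gamma_*)$ over $\U(Q_*)$. It therefore stays at distance at least $\frac12\eta N^{-2}$ from $[-2\eps,2\eps]$. By Lemma~\ref{lem:pair}, the corresponding numbers $m$ satisfy $|m|\leq m_0<1$ on $\U(Q_*)$, where $m_0$ depends only on $\eta$ and the bound on $kN$. Constants in the rest of the proof depend only on $m_0$.

Choose $\sigma_*\in(0,1]$ with $m_0^se^{2\sigma_*}<1$. For each $\{j,l\}\in\M$, with $\chi$ the function belonging to $\Delta_{jl}$, substitute
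\[
\varphi_j=\psi_j+\tfrac12\chi(\psi_j-\psi_l),\qquad\varphi_l=\psi_l-\tfrac12\chi(\psi_j-\psi_l),
\]
and leave the other phases unchanged. The pairs are disjoint, so this defines a change of variables $\Psi=\id+w$, and $\max_j|w_j|_{Q_*,\sigma_*}\leq a$ for a constant $a$. We take $\sigma\geq\sigma_*+\log(1+E(a))$.

By Lemma~\ref{lem:pair}, the field (\ref{eq:nf}) becomes $\tilde\nu+\tilde G$, where $\tilde G=(\D\Psi)^{-1}G\circ\Psi$. On a pair,
\[
\tilde\nu_j=\tfrac12(\nu_j+\nu_l+b),\qquad\tilde\nu_l=\tfrac12(\nu_j+\nu_l-b),
\]
and $\tilde\nu_p=\nu_p$ for the other indices. The matrix $(\D\Psi)^{-1}$ is block diagonal. On each pair it preserves the sum of the two components and multiplies their difference by $(1+\chi')^{-1}$. So (\ref{eq:pairid}) and Lemma~\ref{lem:comp}(a) give
\[
\|\tilde G\|_{Q_*,\sigma_*}\leq C\|G\|_{Q,\sigma}\leq CN^{-2.18}\leq N^{-0.1}\gamma_*^s .
\]

Next we check that $\tilde\nu$ is regular. By (\ref{eq:pairid}), $b'=db/d\Delta$ is bounded on $\U(Q_*)$, and $b'\geq1$ on $Q_*$. The derivatives of $\tilde\nu\cdot n$ with respect to $\nu_j$ and $\nu_l$ are
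\[
\tfrac12(n_j+n_l)\pm\tfrac12b'\,(n_j-n_l).
\]
For one choice of sign, which depends only on $n$, the two terms do not have opposite signs. That derivative has modulus at least $\max\{|n_j|,|n_l|\}$ throughout $Q_*$. For an unpaired index $p$ the derivative is $n_p$. By Theorem~\ref{thm:pairs}(c), passing from the variables $\nu$ to the variables $\omega$ changes these derivatives by $O(N^{-0.29}\|n\|_\infty)$. Hence $\tilde\nu$ is $C$-regular on $Q_*$, and in particular $\Lambda$-regular.

Since $\Lambda=N^{o(1)}$, Theorem~\ref{thm:kam} applies on $Q_*$ with $y=N^{-0.1}$. The exceptional set has conditional probability at most $2N^{-0.1\alpha}$ in each such box, and (b) follows.
\end{proof}

It remains to compute the probabilities of the two cases. This gives our main result.

\begin{theorem}\label{thm:main}
Assume (H), and let $kN\to\kappa\in[0,\infty)$ as $N\to\infty$. Then, with high probability, the Kuramoto system (\ref{eq:kur}) either is quasi-periodic or has a locked pair. The probability that it is quasi-periodic converges to
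\[
\exp\left(-2\kappa\int_{\mathbb{R}}g(x)^2\,dx\right).
\]
\end{theorem}

\begin{proof}
Fix $\eta>0$, and choose $\sigma$ as in Theorem~\ref{thm:crit}. Let $Q$ and $\gamma$ be as in Theorem~\ref{thm:pairs}. Let $S$ be the number of pairs of frequencies that lie in the same dyadic interval of length $\gamma$, and let $S'$ be the number that lie in adjacent ones. Both are determined by $Q$.

The dyadic averages of $g$ converge to $g$ in $L^2$. Hence
\[
\mathbb{E}S=(1+o(1))\,\tfrac12N^2\gamma\int g^2,
\]
which is of order $N^{0.1}$. The variance of $S$ is at most $\mathbb{E}S+\|g\|_\infty^2N^3\gamma^2$, and $\mathbb{E}S'=O(N^{0.1})$. We may therefore restrict attention to boxes on which $S=(1+o(1))\mathbb{E}S$ and $S'\leq N^{0.15}$.

By Theorem~\ref{thm:pairs}(c), there are constants $c_{jl}$, with $|c_{jl}|\leq2N^{-1.99}$, such that
\begin{equation}\label{eq:delta}
\Delta_{jl}(\omega)=\omega_j-\omega_l+c_{jl}+o(N^{-2})
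\end{equation}
uniformly on $Q$. For fixed $t>0$, consider the events
\[
B_{jl}(t)=\big\{|\omega_j-\omega_l+c_{jl}|\leq tN^{-2}\big\},\qquad\{j,l\}\in\M .
\]
Given $Q$, they are independent, because the pairs are disjoint. Each coordinate has conditional density $(1+o(1))/\gamma$ on its interval, uniformly, because $\Lambda\gamma\to0$. There are three cases.
\begin{itemize}
\item If $\omega_j$ and $\omega_l$ lie in the same interval, their difference has density $(1+o(1))/\gamma$ at all points within $3N^{-1.99}$ of the origin. So $B_{jl}(t)$ has probability $(1+o(1))\,2tN^{-2}/\gamma$. All $S$ such pairs belong to $\M$.
\item If they lie in adjacent intervals, $B_{jl}(t)$ forces $\omega_j$ to lie within $3N^{-1.99}$ of the common endpoint. Its probability is $O(N^{-3.99}\gamma^{-2})=O(N^{-0.19})$. The sum over all such pairs is $O(N^{-0.04})$.
\item In every other case $B_{jl}(t)$ is empty.
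\end{itemize}
Consequently, given $Q$, the probability that none of the events $B_{jl}(t)$ occurs is
\begin{equation}\label{eq:poisson}
\left(1-(1+o(1))\frac{2t}{N^2\gamma}\right)^{S}+o(1)=\exp\left(-t\int g^2\right)+o(1).
\end{equation}

Now $2\eps N^2\to2\kappa$. If none of the events $B_{jl}(2\kappa+2\eta)$ occurs, then $\omega\in\mathcal{D}$ by (\ref{eq:delta}). So Theorem~\ref{thm:crit}(b) and (\ref{eq:poisson}) give
\[
\liminf_{N\to\infty}\mathbb{P}(\text{quasi-periodic})\geq\exp\left(-(2\kappa+2\eta)\int g^2\right).
\]
For $\kappa=0$, letting $\eta\to0$ finishes the proof. For $\kappa>0$, take $\eta<\kappa$. If one of the events $B_{jl}(2\kappa-2\eta)$ occurs, Theorem~\ref{thm:crit}(a) applies. Hence
\[
\liminf_{N\to\infty}\mathbb{P}(\text{locked pair})\geq1-\exp\left(-(2\kappa-2\eta)\int g^2\right).
\]
The two properties exclude each other, and the two lower bounds add up to $1$ in the limit $\eta\to0$. This proves both statements.
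\end{proof}

In particular, quasi-periodicity has probability tending to $1$ whenever $k=o(1/N)$, and to a limit less than $1$ whenever $k=\kappa/N$ with $\kappa>0$. The complete graph has $M\sim N^2/2$ edges, so Corollary~\ref{cor:graphs} becomes false for $\eta=0$.

\section{Examples}

The table gives the limit in Theorem~\ref{thm:main} for three standard densities. The last column is the value of $\kappa=kN$ at which this limit equals $\frac12$.

\begin{center}
\begin{tabular}{lccc}
\hline
Density & $\int g^2$ & Limiting probability & Median value of $\kappa$\\
\hline
Uniform on $[-1,1)$ & $1/2$ & $e^{-\kappa}$ & $0.693$\\
Standard normal & $1/(2\sqrt\pi)$ & $e^{-\kappa/\sqrt\pi}$ & $1.229$\\
Standard Lorentzian & $1/(2\pi)$ & $e^{-\kappa/\pi}$ & $2.178$\\
\hline
\end{tabular}
\end{center}

Normal frequencies show how far apart the thresholds of the model lie. Quasi-periodicity is lost at $k$ of order $1/N$. The continuum theory places the onset of partial synchronization at $2/(\pi g(0))\approx1.596$ \cite{Stro00}. By (\ref{eq:VM}), global phase-locking requires $k\geq\|\Omega\|_\infty$, which is about $\sqrt{2\log N}$.

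\section{Conclusion}

For random frequencies, the range of validity of KAM theory in the Kuramoto model ends at coupling strengths of order $1/N$, with the limit law given in Theorem~\ref{thm:main}. At that scale the question reduces to the scalar locking criterion for the closest pairs (Theorems~\ref{thm:pairs} and~\ref{thm:crit}). All other resonances are handled by Theorem~\ref{thm:kam}, which is independent of the dimension and applies equally to other graphs and coupling functions (Corollary~\ref{cor:graphs}).

Our results are asymptotic, and we have not tried to optimize the rate of convergence. They do not describe the regime $kN\to\infty$. In particular, we do not know whether quasi-periodic motion survives, for a small coupling independent of $N$, on a set of frequencies of positive but tiny probability. It would also be interesting to see whether the method yields sharp thresholds for the Hamiltonian chains considered in \cite{Way84}.

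\end{document}
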